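\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\HZ}{\mathrm{H}\Z}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\KW}{\mathrm{KW}}
\newcommand{\kw}{\mathrm{kw}}
\newcommand{\Cell}{\mathrm{Cell}}
\newcommand{\form}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\spe}{sp}

\begin{document}
\title{The $\eta$-inverted motivic sphere over the integers}
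\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14F42, 55Q45, 11E81}
\keywords{motivic homotopy theory, $\eta$-inverted stable homotopy group,
Dedekind domain, absolute purity, Witt theory}

\begin{abstract}
We compute the $\eta$-inverted motivic stable homotopy ring of $\Z$ at the prime
$2$, and the corresponding groups for every Dedekind domain. There is no hypothesis
that $2$ be invertible. The ring for $\Z$ maps onto the image-of-$J$ pattern that
Guillou and Isaksen found over $\R$. The kernel has order two in each positive
Milnor-Witt stem congruent to $0$ or $1$ modulo $4$, and it is zero in the other
stems. We deduce that the Bachmann--Hopkins resolution of the $\eta$-inverted sphere
by connective Witt theory exists over $\Z$, and hence over every base scheme.
\end{abstract}

\maketitle

\section{Introduction}

Inverting the Hopf map $\eta$ turns the motivic stable homotopy groups into objects
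that can be described completely in terms of bilinear forms. Over $\C$, Andrews and
Miller \cite{AM} showed that the resulting ring is
\[
\F_2[\eta^{\pm1},\sigma,\mu_9]/\sigma^2 .
\]
Over $\R$, Guillou and Isaksen \cite{GI} carried out the computation for the
$2$-completed sphere. They found cyclic groups whose orders are those of the
classical image of $J$.

Further fields were treated by Wilson \cite{Wi} and by Ormsby and R\"ondigs
\cite{OR}. Bachmann and Hopkins \cite{BH20} then settled all fields of
characteristic different from $2$, by resolving the $\eta$-inverted sphere with two
copies of connective Witt theory. Bachmann \cite{B22} extended their resolution and
its consequences to Dedekind domains that contain $1/2$.

Two recent papers go beyond this hypothesis. Bachmann and Hopkins \cite{BH26} prove
the Hopkins--Morel equivalence over any base, and they compute the $p$-complete
stable stems of fields of characteristic $p$. Together with \cite{AM}, this
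determines the $\eta$-inverted groups of fields of characteristic $2$. R\"ondigs
\cite{Ro} computes the zeroth Milnor-Witt stem of $\Z$ and shows that the negative
stems vanish. He also proves that connective Witt theory is cellular over Dedekind
domains, and he obtains a purity theorem for the $\eta$-inverted sphere in mixed
characteristic.

The goal of this article is to compute all of the $\eta$-inverted stems of $\Z$, and
of every other Dedekind domain $D$. We use a localization sequence that relates the
groups of $D$ to those of its fraction field and its residue fields. There are two
steps.

First we need purity, in a form that identifies the boundary maps as residues. We
prove it for the sphere itself, with nothing inverted, over every discrete valuation
ring (Theorem \ref{thm:purity}). The argument does not use \cite{Ro} or Hermitian
$K$-theory. Its main point is the convergence of the slice tower of the mod $2$ Moore
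spectrum in mixed characteristic (Theorem \ref{thm:conv}).

Then we must compute the residues at primes above $2$, where the groups of the
residue field have a different shape from those of the fraction field. We detect
these residues in the Adams-Novikov $E_2$-page. This allows us to construct maps out
of Moore spectra, defined over $\Z$, that account for the stems $4m-1$ and $4m$ over
all fields at once.

To state the results, let $\bS=\one[\eta^{-1}]_{(2)}$ be the $2$-local
$\eta$-inverted sphere. For a ring $A$, write $\Pi_n(A)$ for the group $\pi_{n,0}$ of
$\bS$ over $A$. The $\eta$-inverted Milnor-Witt $n$-stem is then
$\Pi_n(A)[\eta^{\pm1}]$. Only the prime $2$ is at issue. With $2$ inverted, the groups
are described by real \'etale homotopy theory \cite{B18}, and for $\Z$ they are the
classical stems $\pi_n^s[1/2]$.

\begin{thm}\label{thm:Z}
\mbox{}
\begin{enumerate}
\item $\Pi_0(\Z)=\Z_{(2)}$.
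\item For $m\geq1$, the group $\Pi_{4m-1}(\Z)$ is cyclic of order $2^{u+1}$ on a
generator $\lambda_m$. Here $2^u$ is the largest power of $2$ that divides $4m$.
\item For $m\geq0$, the group $\Pi_{4m+1}(\Z)$ is $\Z/2$ on a generator $\xi_m$.
\item For $m\geq1$, the group $\Pi_{4m}(\Z)$ is $\Z/2$ on a generator $\zeta_m$.
\item The remaining groups $\Pi_n(\Z)$ vanish.
\end{enumerate}
We have $\lambda_m\xi_n=\zeta_{m+n}$, and all other products of generators of
positive degree are zero. The map $\Pi_*(\Z)\to\Pi_*(\R)$ is onto, and its kernel is
spanned by the classes $\xi_m$ and $\zeta_m$.
\end{thm}

Thus the classes of \cite{GI} in positive stems lift uniquely to $\Z$, where they
support non-zero products.

Now let $D$ be a Dedekind domain with fraction field $K$. All Witt groups in this
article are Witt groups of symmetric bilinear forms, localized at $2$. The second
residue homomorphisms give an exact sequence
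\[
0\to W(D)\to W(K)\to\bigoplus_{\mathfrak p}W(D/\mathfrak p)\to W^1(D)\to0,
\]
which defines $W^1(D)$ \cite[IV.3]{MH}. Let
\[
W_{\mathrm{dy}}(D)=\bigoplus_{\mathfrak p\ni2}W(D/\mathfrak p)
\]
be the part of the sum that is indexed by the maximal ideals containing $2$.

\begin{thm}\label{thm:D}
\mbox{}
\begin{enumerate}
\item Suppose that $K$ does not have characteristic $2$. Then $\Pi_n(D)=0$ for
$n<-1$, while $\Pi_{-1}(D)\cong W^1(D)$ and $\Pi_0(D)\cong W(D)$. For $m\geq1$,
there are isomorphisms of abelian groups
\begin{align*}
\Pi_{4m-3}(D)&\cong W_{\mathrm{dy}}(D),\\
\Pi_{4m-2}(D)&\cong W^1(D)/8m,\\
\Pi_{4m-1}(D)&\cong W(D)/8m\ \oplus\ W^1(D)[8m],\\
\Pi_{4m}(D)&\cong W(D)[8m]\ \oplus\ W_{\mathrm{dy}}(D).
\end{align*}
\item Suppose that $K$ has characteristic $2$. Let $\Lambda=\F_2[a,b]/b^2$, where
$a$ has degree $2$ and $b$ has degree $3$. Then
\[
\Pi_n(D)\cong (W(D)\otimes\Lambda_n)\oplus(W^1(D)\otimes\Lambda_{n+1}).
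\]
\end{enumerate}
\end{thm}

The kernel in Theorem \ref{thm:Z} is concentrated in degrees where it cannot obstruct
the lifting of complexes whose cells have dimensions divisible by $4$. This leads to
our last result. Let $\KW$ be the $2$-localization of the Witt theory spectrum of
Calm\`es, Harpaz, and Nardin \cite{CHN}, and let $\kw$ be its connective cover.

\begin{thm}\label{thm:res}
There is a cofiber sequence
\[
\bS\to\kw\to\Sigma^4\kw
\]
over $\Z$ whose pullback to $\R$ is the sequence of Bachmann and Hopkins. The
pullback of $\kw$ to any field or Dedekind domain is the connective cover of $\KW$
over that base.
\end{thm}

Pulling back gives a two-term resolution of $\bS$ over every scheme. The order of
the argument is opposite to that of \cite{BH20} and \cite{B22}, where the groups are
derived from the resolution. We obtain the second map by lifting from $\R$, and we do
not identify it with an Adams operation over $\Z$.

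\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item $\SH(A)$ is the motivic stable $\infty$-category of a ring $A$, with unit
$\one$. A spectrum and its pullbacks usually have the same name.
\item $\Gamma(A,E)$ is the spectrum of maps $\one\to E$ in $\SH(A)$, and
$\pi_{p,w}E(A)$ is $\pi_0\Gamma(A,\Sigma^{-p,-w}E)$. These commute with filtered
colimits in $A$, a fact that we call continuity.
\item $\Cell(n)$ is the localizing subcategory generated by the spheres $S^{p,w}$
with $w\geq n$. A spectrum is cellular if it lies in the localizing subcategory
generated by all spheres.
\item $f_n$ and $s_n$ are the effective covers and the slices.
\item $\HZ$ is Spitzweck's motivic cohomology spectrum \cite{S18}, which represents
the complexes $\Z(w)$. The fiber of the unit $\one\to\MGL$ is $\overline M$.
\item $\Ext^{s,t}$ is the classical $2$-local Adams-Novikov $E_2$-page, and
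$\alpha_n$ is a generator of the cyclic group $\Ext^{1,2n}$.
\item A unit $u$ determines classes $[u]$ in $\pi_{-1,-1}\one$ and
$\form u=1+\eta[u]$ in $\pi_{0,0}\one$.
\item $G[q]$ is the kernel of multiplication by $q$ on an abelian group $G$.
\item A discrete valuation ring $V$ has uniformizer $t$, fraction field $K$, and
residue field $k$. The closed and generic points are included by $i$ and $j$.
\end{enumerate}

\subsection{Grading conventions}

The group $\pi_{p,w}$ has weight $w$ and Milnor-Witt degree $p-w$. Connectivity of
motivic spectra refers to the homotopy $t$-structure, in which $S^{p,w}$ is
$(p-w)$-connective. An $\bS$-module $E$ is a spectrum on which $\eta$ and the odd
integers act invertibly. Its homotopy groups depend only on the Milnor-Witt degree,
so we write $\pi_nE$ for $\pi_{n,0}E$ and suppress powers of $\eta$.

\subsection{Results from the literature}

\begin{thm}[\cite{Mo}, {\cite[Section 3]{SS}}]\label{thm:morel}
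Over a noetherian ring of dimension $d$, the group $\pi_{p,w}\one$ vanishes when
$p-w<-d$. Over a field $F$, we have $\pi_{w,w}\one=K^{MW}_{-w}(F)$, and hence
$\Pi_0(F)=W(F)$.
\end{thm}

In particular, $4\eta=0$ in positive characteristic, and $2\eta=0$ over $\C$ and in
characteristic $2$.

\begin{thm}[\cite{BH20}, \cite{B22}]\label{thm:BH20}
Over $\Z[1/2]$ there is a cofiber sequence
\[
\bS\to\kw\xrightarrow{\varphi}\Sigma^4\kw
\]
and a Bott class $\beta$ in $\pi_4\kw$, compatibly with base change to fields. For a
field $F$ of characteristic not $2$, we have $\pi_*\kw(F)=W(F)[\beta]$ and
$\varphi(\beta^m)=(9^m-1)\beta^{m-1}$.
\end{thm}

The integers $9^m-1$ and $8m$ have the same $2$-adic valuation. So for such a field
and $m\geq1$,
\begin{equation}\label{eq:fields}
\Pi_{4m-3}(F)=\Pi_{4m-2}(F)=0,\quad
\Pi_{4m-1}(F)=W(F)/8m,\quad \Pi_{4m}(F)=W(F)[8m].
\end{equation}

\begin{rmk}\label{rmk:cells}
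The fibers of the iterates of $\varphi$ filter $\kw$ with quotients
$\Sigma^{4n}\bS$ for $n\geq0$. The filtration is exhaustive, because the colimit of
the spectra $\Sigma^{4n}\kw$ is infinitely connective and therefore zero
\cite[Corollary 3.8]{SS}. In particular, $\kw$ is cellular over $\Z[1/2]$.
\end{rmk}

\begin{thm}[{\cite[Section 1.2]{BH26}}]\label{thm:BH26}
\mbox{}
\begin{enumerate}
\item Over any base, $\HZ$ is the quotient of $\MGL$ by a sequence of polynomial
generators of the Lazard ring $L_*$.
\item For a field $F$ of characteristic $2$, the $K^{MW}_*(F)$-module
$\pi_{*,*}\one^\wedge_2(F)$ is isomorphic to
$\Ext\otimes_{\Z[\eta]}K^{MW}_*(F)^\wedge_2$. Here $\Ext^{s,2w}$ lies in bidegree
$(2w-s,w)$, and $\eta$ acts on $\Ext$ as $\alpha_1$.
\end{enumerate}
\end{thm}

Part (1) implies that $\HZ$ is cellular. Over a field or a Dedekind domain, we have
$s_0\one=\HZ$ \cite[Theorem B.4]{BHo}. By \cite{S10}, part (1) then implies that
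$s_n\MGL=\Sigma^{2n,n}\HZ\otimes L_n$, and that $f_n\MGL$ is a colimit of spectra
$\Sigma^{2r,r}\MGL$ with $r\geq n$. Over a field, it follows that
$\pi_{2w,w}\MGL=L_w$ and that $\pi_{p,w}\MGL=0$ for $p<2w$.

\begin{thm}[\cite{AM}]\label{thm:AM}
The ring $\alpha_1^{-1}\Ext$ is $\F_2[\alpha_1^{\pm1},\alpha_3,\alpha_4]/\alpha_4^2$,
and $\alpha_5$ is non-zero in it. In the Adams-Novikov spectral sequence for the
$2$-completed $\C$-motivic sphere, $\alpha_4$ and $\alpha_5$ detect homotopy classes
$\sigma$ and $\mu_9$.
\end{thm}

We identify $\Lambda=\F_2[a,b]/b^2$ with the weight zero part of
$\alpha_1^{-1}\Ext$, by setting $a=\alpha_1^{-3}\alpha_3$ and
$b=\alpha_1^{-4}\alpha_4$. Note that $\Lambda_n$ is $\F_2$ for $n=0$ and for
$n\geq2$, and that it is zero otherwise.

\begin{thm}\label{thm:HZ}
Let $V$ be a discrete valuation ring of mixed characteristic. Let $B$ be a henselian
local ring that is ind-smooth over $V$ or over a field.
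\begin{enumerate}
\item There is an equivalence $i^!\HZ\simeq\Sigma^{-2,-1}\HZ$ in $\SH(k)$.
\item If $2\neq0$ in $B$, then $H^r(B;\Z/2(w))$ embeds in
$H^r_{\text{\rm\'et}}(B[1/2];\Z/2)$. If $2=0$ in $B$, then this group is zero for
$r\neq w$, and for $r=w$ it embeds in the absolute differential $w$-forms of the
fraction field of $B$.
\item Let $\Z/2(w)^{\mathrm{lse}}$ be the left Kan extension of $\Z/2(w)$ from smooth
$\Z$-algebras to all rings. Then $\Z/2(w)^{\mathrm{lse}}(B)\to\Z/2(w)(B)$ is an
equivalence.
\end{enumerate}
\end{thm}

Part (1) is due to Spitzweck \cite{S18}; see also \cite[Section 4]{FS}. For part (2),
see \cite{Ge}, \cite[Theorem C]{BK}, and \cite{GL}. Part (3) combines
\cite[Corollary 2.12]{Bo} with \cite[Theorem A]{BK}. The comparison of the complexes
used there with the theory represented by $\HZ$ is treated in \cite{BEM}.

\section{Convergence of the slice tower}

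\begin{lemma}\label{lem:slices}
Over $\Z$ and for $n\geq0$, the spectrum $f_n\one$ lies in $\Cell(n)$. The slice
$s_n\one$ is a finite extension of spectra $\Sigma^{p,n}\HZ$ with $p\geq n$.
\end{lemma}

\begin{proof}
The Schubert cells of $\MGL$ show that $\overline M$ lies in $\Cell(1)$. The sphere
has a finite filtration whose quotients are $\overline M^{\wedge(n+1)}$ and
$\MGL\wedge\overline M^{\wedge s}$ for $0\leq s\leq n$. The first of these lies in
$\Cell(n+1)$. The spectrum $\MGL\wedge\overline M^{\wedge s}$ is a sum of spectra
$\Sigma^{2r-s,r}\MGL$ with $r\geq s$, and there are finitely many summands for each
$r$. By the consequences of Theorem \ref{thm:BH26}(1), its $n$-effective cover lies
in $\Cell(n)$, and its $n$th slice is a finite sum of copies of
$\Sigma^{2n-s,n}\HZ$.
\end{proof}

Let $Q_n$ be the cofiber of $(f_n\one)/2\to\one/2$ over $\Z$. We pull this tower back
to other bases. Over a field, Lemma \ref{lem:slices} shows that the result is the
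slice tower of $\one/2$.

\begin{lemma}\label{lem:weights}
Let $F$ be a field of transcendence degree at most $d$ over $\F_2$, and let $X$ lie
in $\Cell(n)$. Then $\pi_{p,w}(X/2)(F)=0$ for $w<n-d$.
\end{lemma}

\begin{proof}
It suffices to treat $X=\one$ and $n=0$. For $r\geq1$, the group $K^{MW}_r(F)/2$ is
the $r$th power of the fundamental ideal of $W(F)$ \cite{Mo,Ca}. This power vanishes
for $r>d$ because $[F:F^2]\leq2^d$ \cite[III.5]{MH}. Since $\Ext$ is concentrated in
non-negative weights, Theorem \ref{thm:BH26}(2) shows that
$\pi_{p,w}\one^\wedge_2(F)=0$ for $w<-d$.
\end{proof}

Let $\Q_p^h$ be the fraction field of the henselization of $\Z_{(p)}$. It has
cohomological dimension $2$.

\begin{prop}\label{prop:conv-field}
Let $F$ be a field of finite transcendence degree over $\F_p$ or over $\Q_p^h$. Then
$\one/2\to\lim_nQ_n$ is an equivalence in $\SH(F)$.
\end{prop}

\begin{proof}
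Levine \cite[Theorem 4]{Le} proves that the slice tower of a compact spectrum
converges over a field of finite cohomological dimension, once the exponential
characteristic is inverted. This covers all cases except characteristic $2$.

In characteristic $2$, let $U$ be a smooth affine $F$-scheme. It is a cofiltered
limit of smooth affine $\F_2$-schemes $U'$ whose dimensions are bounded by some $d$.
Over $\F_2$, sections of the homotopy sheaves of a motivic spectrum are detected at
generic points \cite{Mo}. By Lemmas \ref{lem:slices} and \ref{lem:weights}, the
homotopy sheaves of $(f_n\one)/2$ in weight $w$ therefore vanish on the small
Nisnevich site of $U'$ when $n>w+d$. Hence $\pi_{*,w}((f_n\one)/2)(U)=0$ for these
$n$, and $\lim_n(f_n\one)/2=0$.
\end{proof}

For the rest of this section, $V$ is a henselian discrete valuation ring of mixed
characteristic $(0,p)$, and $K$ has finite transcendence degree over $\Q$. Then $K$
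contains $\Q_p^h$, so Proposition \ref{prop:conv-field} applies to both $K$ and $k$.
The difficulty is that $i^*$ need not commute with limits.

Let $S$ be $V$ or $k$. Write $T_S=\lim_nQ_n$ for the limit in $\SH(S)$, and let
$R_{n,S}$ be the fiber of $T_S\to Q_n$. For $E$ in $\SH(S)$ and an $S$-algebra $B$,
put $E^w(B)=\Gamma(B,\Sigma^{w,w}E)$. By a \emph{$d$-stalk} over $S$, we mean the
henselization of a local ring of a smooth $S$-scheme of relative dimension $d$.

\begin{lemma}\label{lem:conn}
There is a constant $c$ such that the spectrum $R_{n,S}^w(B)$ is
$(n+w-d-c)$-connective for all $n$, $w$, $d$, and all $d$-stalks $B$ over $S$.
\end{lemma}

\begin{proof}
We first find $c$ such that $H^r(B;\Z/2(w))=0$ for $r>d+c$ and all $w$. We apply
Theorem \ref{thm:HZ}(2) in three cases. If $2=0$ in $B$, then the differential forms
vanish in degrees above $d+\operatorname{trdeg}k$. If $2$ is a unit in $B$, then the
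\'etale cohomology of $B$ is that of its residue field, which has transcendence
degree at most $d$ over $k$ or $K$. In the remaining case, $B[1/2]$ is a filtered
colimit of smooth $K$-algebras of dimension $d$. By Artin vanishing, its
cohomological dimension at $2$ is at most $d+\operatorname{cd}_2K$.

Lemma \ref{lem:slices} now shows that $((s_m\one)/2)^w(B)$ is
$(m+w-d-c)$-connective. By Nisnevich descent, the value of $((s_m\one)/2)^w$ on any
smooth $S$-algebra of relative dimension $d$ is $(m+w-2d-c-1)$-connective. So each
homotopy group of the tower $Q_m^w$ stabilizes uniformly on these algebras. By
passage to the colimit, each homotopy group of $T_S^w(B)$ agrees with that of
$Q_m^w(B)$ for large $m$. The result follows by applying the bound for
$(s_m\one)/2$ to all $m\geq n$.
\end{proof}

The bound in Lemma \ref{lem:conn} drops by one for each added dimension. The next
resolution adds just one dimension in each simplicial degree, so the two effects will
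cancel. The use of henselian resolutions to evaluate Kan extensions follows an
argument of Mathew \cite[Appendix A]{EHKSY}.

\begin{lemma}\label{lem:bar}
Let $A$ be a $d$-stalk over $k$. There is an augmented simplicial $V$-algebra
$B_\bullet\to A$ such that:
\begin{enumerate}
\item $B_m$ is a $(d+m)$-stalk over $V$.
\item If a functor $G$ to spectra is left Kan extended from smooth $V$-algebras, or
from smooth $\Z$-algebras, then $|G(B_\bullet)|\to G(A)$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Smooth $k$-schemes lift locally to $V$, so $A=B_0/t$ for a $d$-stalk $B_0$ over $V$.
Let $V[x]$ act on $B_0$ by $x\mapsto t$ and on $V$ by $x\mapsto0$. The bar
construction $\mathrm{Bar}_V(B_0,V[x],V)$ is $B_0[x_1,\dots,x_m]$ in degree $m$.
Define $B_m$ by henselizing at the ideal generated by the variables and the maximal
ideal of $B_0$. The simplicial operators preserve these ideals, and (1) holds.

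Henselize $\mathrm{Bar}_V(B_0,V[x],V[x])$ in the same way to obtain $B'_\bullet$. The
extra degeneracy consists of ring maps that preserve the chosen maximal ideals, so it
extends to $B'_\bullet$. Thus $B'_\bullet\to B_0$ is a weak equivalence.
Multiplication by the last variable is an injective simplicial endomorphism of
$B'_\bullet$ with cokernel $B_\bullet$, and it lies over multiplication by $t$ on
$B_0$. Therefore $B_\bullet\to A$ is a weak equivalence.

Both sides of (2) commute with colimits in $G$. It is thus enough to show that
$\Hom_V(C,B_\bullet)\to\Hom_V(C,A)$ is a weak equivalence for each smooth $V$-algebra
$C$. For a smooth $\Z$-algebra, apply this to its base change. Fix $f\colon C\to A$.
Since $A$ is local, $f$ factors through a localization $C[1/g]$ that is \'etale over
some $V[y_1,\dots,y_r]$. Every lift of $f$ to $B_m$ inverts $g$. As $B_m$ is
henselian, such lifts correspond bijectively to lifts of $f(y_1),\dots,f(y_r)$. The
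fiber over $f$ is therefore a product of $r$ fibers of $B_\bullet\to A$, and it is
contractible.
\end{proof}

\begin{thm}\label{thm:conv}
For $V$ as above, $\one/2\to\lim_nQ_n$ is an equivalence in $\SH(V)$.
\end{thm}

\begin{proof}
The functors $i^*$ and $j^*$ are jointly conservative, and $j^*$ preserves limits. By
Proposition \ref{prop:conv-field}, it remains to show that $i^*T_V\to T_k$ is an
equivalence.

For $E$ in $\SH(V)$, let $LE^w$ be the left Kan extension of $E^w$ from smooth
$V$-algebras. Its restriction to smooth $k$-algebras is the presheaf inverse image of
$E^w$. Hence $i^*E$ is the motivic spectrum associated to the
$\mathbb G_m$-prespectrum $(LE^w)_{w\geq0}$. A map of prespectra that is an
equivalence on Nisnevich stalks at each level induces an equivalence of motivic
spectra. So it suffices to show that
\begin{equation}\label{eq:stalk}
LT_V^w(A)\to T_k^w(A)
\end{equation}
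is an equivalence for every $d$-stalk $A$ over $k$.

Choose $B_\bullet$ as in Lemma \ref{lem:bar}, so that $LE^w(A)=|E^w(B_\bullet)|$.
Lemma \ref{lem:bar}(2) and Theorem \ref{thm:HZ}(3) show that $LE^w(A)\to E^w(A)$ is
an equivalence when $E$ is a bigraded suspension of $\HZ/2$. By Lemma
\ref{lem:slices}, the same holds for $E=Q_n$. For every $n$, the cofiber of
\eqref{eq:stalk} is therefore the cofiber of
\[
|R^w_{n,V}(B_\bullet)|\to R^w_{n,k}(A).
\]
The target is $(n+w-d-c)$-connective by Lemma \ref{lem:conn}. The $m$th quotient in
the skeletal filtration of the source is a retract of $\Sigma^mR^w_{n,V}(B_m)$, which
is also $(n+w-d-c)$-connective. Since $n$ is arbitrary, the cofiber of
\eqref{eq:stalk} is zero.
\end{proof}

\section{Purity and residues}

Now let $V$ be any discrete valuation ring. For $E$ in $\SH(V)$, multiplication by
the classes $1$ and $[t]$ gives a natural map
\[
\theta_E\colon i^*E\oplus\Sigma^{-1,-1}i^*E\to i^*j_*j^*E.
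\]
There is a cofiber sequence $i^!E\to i^*E\to i^*j_*j^*E$. So $\theta_E$ is an
equivalence if and only if the induced map
$\theta'_E\colon\Sigma^{-1,-1}i^*E\to\Sigma i^!E$ is an equivalence.

\begin{thm}\label{thm:purity}
For every discrete valuation ring $V$ and every cellular $E$ in $\SH(V)$, the map
$\theta_E$ is an equivalence. In particular, $i^!\one\simeq\Sigma^{-2,-1}\one$.
\end{thm}

The case of equal characteristic is known; see \cite{DFJK}. For $\one[\eta^{-1}]$ in
mixed characteristic, purity is due to R\"ondigs \cite{Ro}. The splitting of
$i^*j_*\HZ$ was used by Frankland and Spitzweck \cite{FS} to pass from characteristic
zero to characteristic $p$, and we will use Theorem \ref{thm:purity} in the same way.

\begin{proof}
All of the functors involved preserve colimits and bigraded suspensions. If $P$ is
the cofiber of $\theta_\one$, then the cofiber of $\theta_E$ is $P\wedge i^*E$ for
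cellular $E$. We must show that $P=0$.

The formation of $\theta_\one$ commutes with smooth base change. By continuity, it
also commutes with filtered colimits of pairs $(V,t)$. If $V$ contains a prime field
$F$, then $F[t]\to V$ is a regular map, so it is ind-smooth by Popescu's theorem. The
claim then follows from homotopy purity for the origin of the affine line.

If $V$ has mixed characteristic, then it is the union of the discrete valuation rings
$V\cap K'$, where $K'$ ranges over the finitely generated subfields of $K$ that
contain $t$. Henselization does not change $P$. We may thus assume that $V$ is as in
Theorem \ref{thm:conv}.

By Theorem \ref{thm:HZ}(1), we can view $\theta'_{\HZ}$ as an endomorphism of
$\Sigma^{-1,-1}\HZ$. Since $\HZ=s_0\one$, it is multiplication by an integer, which
can be read off from $\pi_{-1,-1}$. The localization sequence identifies
$\pi_{-1,-1}\Sigma i^!\HZ$ with $K^\times/V^\times$, and $\theta'_{\HZ}$ takes $1$ to
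the generator $t$. So $\theta'_{\HZ}$ is an equivalence, and $P\wedge\HZ=0$.

It follows that each $\theta'_{Q_n}$ is an equivalence. Proposition
\ref{prop:conv-field} gives $i^*(\one/2)=\lim_ni^*Q_n$. Theorem \ref{thm:conv} gives
$i^!(\one/2)=\lim_ni^!Q_n$, because $i^!$ is a right adjoint. Hence
$\theta'_{\one/2}$ is an equivalence, and $2$ is invertible on $P$. Since $4\eta=0$
over $k$, the map $\eta$ is zero on $P$.

Next we check that $P$ is bounded below. This can be tested on function fields $F$ of
smooth $k$-schemes \cite[Section 2]{Ho}. Such an $F$ is the residue field of a
discrete valuation ring $V'$ that is essentially smooth over $V$. Apply Theorem
\ref{thm:morel} to $V'$ and to its fraction field. The localization sequence shows
that $\pi_{p,w}(i^!\one)(F)=0$ for $p-w<-1$, as required.

If $P$ were non-zero, then it would have a lowest non-zero homotopy module $M$. The
zeroth homotopy module of $\HZ$ is $K^{MW}_*/\eta$, so the homotopy module of
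$P\wedge\HZ$ in the same degree would be $M/\eta=M$. This contradicts
$P\wedge\HZ=0$.
\end{proof}

For cellular $E$ over $V$, we obtain a natural map of spectra
\[
\Phi\colon\Gamma(K,E)\to\Gamma(k,i^*j_*j^*E)\simeq
\Gamma(k,E)\oplus\Gamma(k,\Sigma^{-1,-1}E).
\]
We call its first component the specialization map $\spe$. It takes a class that is
defined over $V$ to its reduction over $k$.

When $E$ is an $\bS$-module, we can replace the basis $1,[t]$ by $1,\form t$. Define
residue maps $\partial^1,\partial\colon\pi_nE(K)\to\pi_nE(k)$ by
\[
\Phi(x)=\partial^1x+\form t\,\partial x .
\]
Then $\spe=\partial^1+\partial$. The maps $\partial^1$ and $\partial$ are natural in
$E$, and they are compatible with henselization of $V$. Because $i^*j_*j^*$ is lax
monoidal, $\Phi$ respects products, where $\form t^2=1$. This has three consequences.
\begin{enumerate}
\item Multiplication by $\form t$ interchanges $\partial^1$ and $\partial$.
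\item The map $\spe\colon\Pi_*(K)\to\Pi_*(k)$ is a ring homomorphism, and $\partial$
is linear over $\Pi_*(V)$.
\item For a unit $u$ of $V$, we have $\partial\form u=0$ and
$\partial\form{ut}=\form{\bar u}$. So $\partial$ is the classical second residue on
$\Pi_0(K)=W(K)$.
\end{enumerate}

\begin{prop}\label{prop:gersten}
Let $E$ be a cellular $\bS$-module over a Dedekind domain $D$ with fraction field
$K$. Choose a uniformizer at each maximal ideal. There is a long exact sequence of
$\Pi_*(D)$-modules
\[
\cdots\to\pi_nE(D)\to\pi_nE(K)\xrightarrow{\partial}
\bigoplus_{\mathfrak p}\pi_nE(D/\mathfrak p)\xrightarrow{\delta}\pi_{n-1}E(D)\to\cdots
\]
that is natural in $E$.
\end{prop}

\begin{proof}
Remove finitely many closed points from $\operatorname{Spec}D$, and form the
localization sequence. At each of these points, Theorem \ref{thm:purity} identifies
$\Sigma i^!E$ with the summand $\form t\cdot i^*E$ of $i^*j_*j^*E$. So the boundary
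map is $\partial$. Now take the colimit over all finite sets of closed points.
\end{proof}

\section{Specialization to characteristic $2$}

We will detect specializations with an edge homomorphism of the Adams-Novikov
spectral sequence. It is a form of the Chow truncation of \cite{BKWX}. Its use here
is suggested by the principle in \cite{BH26} that characteristic $p$ resembles the
cofiber of $\tau$.

For a field $F$ and a weight $w$, consider the cosimplicial spectrum
\[
Y_F^\bullet=\Gamma\bigl(F,\Sigma^{-2w,-w}\MGL^{\wedge(\bullet+1)}\bigr)_{(2)}.
\]
Its terms are connective, and $\pi_0Y_F^\bullet$ is the classical $2$-local cobar
construction in internal degree $2w$. All classes in $\pi_0Y_F^\bullet$ are defined
over $\Z$. The maps
\begin{equation}\label{eq:edge}
\Gamma(F,\Sigma^{-2w,-w}\one)_{(2)}\to\Tot Y_F^\bullet\to\Tot\pi_0Y_F^\bullet
\end{equation}
induce homomorphisms $e\colon\pi_{2w-s,w}\one(F)_{(2)}\to\Ext^{s,2w}$. These are
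multiplicative and natural in $F$. We have $e(\eta)=\alpha_1$, since $\eta$ attaches
the cell of $\MGL$ of weight one. Also $e([u])=0$, since $[u]$ has negative weight.
Inverting $\eta$ gives a ring map
\[
e\colon\Pi_*(F)\to\Lambda,
\]
which is the rank modulo $2$ in degree zero.

The groups in the next result are those given by \cite{BH26} and \cite{AM}. What we
need is that $e$ detects their generators.

\begin{prop}\label{prop:char2}
The map $e\colon\Pi_*(\F_2)\to\Lambda$ is an isomorphism. For every field $F$ of
characteristic $2$, the product map $W(F)\otimes\Pi_*(\F_2)\to\Pi_*(F)$ is an
isomorphism.
\end{prop}

\begin{proof}
The mod $2$ motivic cohomology of $\F_2$ is concentrated in bidegree $(0,0)$. Hence
$\pi_{*,*}(\MGL/2)(\F_2)=L_*/2$, and the second map in \eqref{eq:edge} is an
equivalence modulo $2$. The fiber of the map to $\Tot_{n-1}Y^\bullet_{\F_2}$ is
$\Gamma(\F_2,\Sigma^{-2w,-w}\overline M^{\wedge n})_{(2)}$. By Lemma
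\ref{lem:weights}, this vanishes modulo $2$ for $n>w$. So the first map is also an
equivalence modulo $2$.

The fiber of \eqref{eq:edge} thus has uniquely $2$-divisible homotopy groups. Before
$\eta$ is inverted, the kernel of $e$ is $2$-divisible and its cokernel has no
$2$-torsion. Since $2\eta=0$, both are killed by $\eta$. This proves the first claim.

In the same way, $\eta$ kills the homotopy of the fiber of $\one\to\one^\wedge_2$
over $F$. Theorem \ref{thm:BH26}(2) then shows that $\Pi_n(F)$ is isomorphic to
$W(F)\otimes\Lambda_n$ as a $W(F)$-module. It is zero or free of rank one over the
local ring $W(F)$. The map $e$ kills the maximal ideal of $W(F)$, so every element
with non-zero image under $e$ is a generator.
\end{proof}

From now on we identify $\Pi_*(\F_2)$ with $\Lambda$. Let $\K=\Q_2^h$, with
uniformizer $2$. This field contains $\sqrt{-7}$, so $-1$ is a sum of four squares
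and $8W(\K)=0$. By \eqref{eq:fields}, the groups $\Pi_{4m-1}(\K)$ and $\Pi_{4m}(\K)$
are free $W(\K)$-modules of rank one.

\begin{lemma}\label{lem:sp}
Let $n$ be $4m-1$ or $4m$, with $m\geq1$. Then $\spe\colon\Pi_n(\K)\to\Pi_n(\F_2)$
takes every $W(\K)$-module generator to the non-zero element.
\end{lemma}

\begin{proof}
It suffices to show that $\spe$ is non-zero in degree $n$. Specialization gives a map
$Y_\K^\bullet\to Y_{\F_2}^\bullet$ that is compatible with the augmentations. It is
the identity on $\pi_0$, because those classes are defined over $\Z$. Hence
$e\circ\spe=e$.

Embed $\K$ in $\C$. By Theorem \ref{thm:BH20}, the map $\Pi_n(\K)\to\Pi_n(\C)$ is the
rank map $W(\K)\to\F_2$, so it is onto. It remains to show that $e$ is non-zero on
$\Pi_n(\C)$.

Complete \eqref{eq:edge} at $2$. The second map induces a map from the
$\C$-motivic Adams-Novikov spectral sequence to a spectral sequence that is
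concentrated on one line. By Theorem \ref{thm:AM}, the completed map $e$ therefore
takes $\sigma$ and $\mu_9$ to $\alpha_4$ and $\alpha_5$. The classes $\eta\sigma$ and
$\eta\mu_9$ lift to the uncompleted sphere, since $\eta$ kills the homotopy of the
fiber of completion. So the image of $e\colon\Pi_*(\C)\to\Lambda$ is a subring that
contains $b$ and $a^2$. It contains $a^{2m-2}b$ and $a^{2m}$.
\end{proof}

Let $q$ be the largest power of $2$ that divides $8m$, and let $C_m=\bS/q$. Over
every field, $\Pi_{-1}$ and $\Pi_1$ vanish. Hence
\[
\pi_0C_m(F)=W(F)/q\quad\text{and}\quad\pi_1C_m(F)=W(F)[q].
\]

\begin{prop}\label{prop:moore}
For each $m\geq1$, there is a map $\ell_m\colon\Sigma^{4m-1}C_m\to\bS$ over $\Z$ that
induces isomorphisms on $\pi_{4m-1}$ and $\pi_{4m}$ over every field.
\end{prop}

\begin{proof}
Call a map \emph{good} over $F$ if it induces these two isomorphisms over $F$. We
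construct a map over $\Z[1/2]$ and then correct its residue at $2$.

By Remark \ref{rmk:cells} and Proposition \ref{prop:gersten}, the group
$\pi_{4n}\kw(\Z[1/2])$ embeds in $\pi_{4n}\kw(\Q)$. So over $\Z[1/2]$ we have
$\varphi(\beta^m)=qv\beta^{m-1}$ for an odd integer $v$. The classes $\beta^m$ and
$v\beta^{m-1}$ extend to a map of cofiber sequences
\[
\begin{array}{ccccc}
\Sigma^{4m-1}C_m&\longrightarrow&\Sigma^{4m}\bS&\xrightarrow{\ q\ }&\Sigma^{4m}\bS\\
\downarrow{\scriptstyle\ell}&&\downarrow&&\downarrow\\
\bS&\longrightarrow&\kw&\xrightarrow{\ \varphi\ }&\Sigma^4\kw .
\end{array}
\]
The long exact sequences show that $\ell$ is good over all fields of characteristic
not $2$.

Let $E$ be the dual of $\Sigma^{4m-1}C_m$, and view $\ell$ as an element of
$\pi_0E(\Z[1/2])$. It extends over $\Z$ if and only if its residue $\partial\ell$ at
$2$ vanishes. This residue lies in the middle of the exact sequence
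\[
0\to\Pi_{4m}(\F_2)\to\pi_0E(\F_2)\to\Pi_{4m-1}(\F_2)\to0 .
\]
Its image on the right is $\partial\lambda$, where $\lambda$ is the restriction of
$\ell$ to the bottom cell. The class $\lambda$ generates $\Pi_{4m-1}(\K)$. By Lemma
\ref{lem:sp}, exactly one of $\partial^1\lambda$ and $\partial\lambda$ is non-zero.
After multiplying $\ell$ by the unit $\form2$ if necessary, we may assume that
$\partial\lambda=0$. Then $\partial\ell$ lies in $\Pi_{4m}(\F_2)=\F_2$.

Let $\epsilon=\form2-1$. In $W(\Q)$ we have $2\epsilon=0$ and $\epsilon^2=0$. Thus
$\varphi(\epsilon\beta^m)=0$, and $\epsilon\beta^m$ lifts to a class $y$ in
$\Pi_{4m}(\Z[1/2])$. Over $\K$ we have $y=\epsilon\gamma$, where $\gamma$ is the
generator that maps to $\beta^m$. Lemma \ref{lem:sp} gives
\[
\partial y=\partial^1\gamma-\partial\gamma=\spe\gamma\neq0 .
\]
If $\partial\ell\neq0$, add to $\ell$ the composite of $y$ with the projection of
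$\Sigma^{4m-1}C_m$ onto its top cell. This makes $\partial\ell$ zero. Over a field of
characteristic not $2$, it leaves the map on $\pi_{4m-1}$ unchanged. The map on
$\pi_{4m}$ was multiplication by a unit on $W(F)[q]$, and that unit changes by the
nilpotent element $\epsilon$. So $\ell$ is still good over these fields. Let $\ell_m$
be an extension over $\Z$.

For $r=0$ and $r=1$, the composite
\[
\pi_rC_m(\K)\xrightarrow{\ell_m}\Pi_{4m-1+r}(\K)\xrightarrow{\spe}\Pi_{4m-1+r}(\F_2)
\]
is onto. By naturality of $\spe$, it factors through the map that $\ell_m$ induces on
$\pi_rC_m(\F_2)=\F_2$. So $\ell_m$ is good over $\F_2$. By Proposition
\ref{prop:char2} and $W(F)$-linearity, it is good over every field $F$ of
characteristic $2$.
\end{proof}

\section{The homotopy groups of Dedekind domains}

We will solve the extension problems with the following standard fact.

\begin{lemma}\label{lem:split}
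Let $X$ be a classical spectrum, and let $q\geq4$ be a power of $2$. Then the
surjection $\pi_n(X/q)\to(\pi_{n-1}X)[q]$ has an additive section.
\end{lemma}

\begin{proof}
The target has bounded exponent, so it is a sum of cyclic groups. It suffices to lift
each element $x$ of order $r\geq2$ to an element that is killed by $r$. Lift $x$ to
$\pi_n(X/r)$, and apply the map $X/r\to X/q$ that has degree $q/r$ on the bottom cell
of the Moore spectrum and degree one on the top cell. If $r\geq4$, then $r$ kills
$X/r$. If $r=2$, then twice the lift is the product of $x$ with the topological Hopf
map, placed on the bottom cell. This is killed by the even number $q/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
We apply Proposition \ref{prop:gersten} to $\bS$.

Suppose first that $K$ has characteristic $2$. The classes of $\Lambda$ are defined
over $D$. By Proposition \ref{prop:char2}, the map $\partial$ is the tensor product
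of the classical residue map with $\Lambda$. All of the groups are $\F_2$-vector
spaces, so part (2) follows.

Now suppose that $K$ does not have characteristic $2$. Over every field, $\Pi_n$
vanishes for $n<0$ and for $n=1$. This gives $\Pi_n(D)$ for $n\leq0$.

Let $m\geq1$. By \eqref{eq:fields}, the group $\Pi_n(K)$ vanishes when $n$ is $1$ or
$2$ modulo $4$. For such $n\geq2$, Proposition \ref{prop:char2} gives
$\bigoplus_{\mathfrak p}\Pi_n(D/\mathfrak p)\cong W_{\mathrm{dy}}(D)$. Taking
$n=4m-2$, we find that
$\delta\colon W_{\mathrm{dy}}(D)\to\Pi_{4m-3}(D)$ is an isomorphism.

The map $\ell_m$ induces a map from the long exact sequence for
$\Sigma^{4m-1}C_m$ to the one for $\bS$. It identifies the maps $\partial$ in degrees
$4m-1$ and $4m$ with the classical residue maps
\[
W(K)/q\to\bigoplus_{\mathfrak p}W(D/\mathfrak p)/q
\quad\text{and}\quad
W(K)[q]\to\bigoplus_{\mathfrak p}W(D/\mathfrak p)[q].
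\]
The group $\Pi_{4m-2}(D)$ is the cokernel of the first map, which is $W^1(D)/q$.

The five lemma shows that $\ell_m\colon\pi_0C_m(D)\to\Pi_{4m-1}(D)$ is an
isomorphism. By Lemma \ref{lem:split}, applied to $\Gamma(D,\bS)$, the source is
$\Pi_0(D)/q\oplus\Pi_{-1}(D)[q]$.

Finally, the kernel of the second residue map is $W(D)[q]$. So there is an exact
sequence
\[
0\to W_{\mathrm{dy}}(D)\xrightarrow{\delta}\Pi_{4m}(D)\to W(D)[q]\to0 .
\]
Lemma \ref{lem:split} provides a section of $\pi_1C_m(D)\to W(D)[q]$. Its composite
with $\ell_m$ splits the sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z}]
We have $W(\Z)=\Z_{(2)}$ and $W^1(\Z)=0$ \cite[IV.2]{MH}, while
$W_{\mathrm{dy}}(\Z)=\Z/2$. Theorem \ref{thm:D} gives the groups. Its proof shows
that we can take $\lambda_m$ to be the restriction of $\ell_m$ to the bottom cell,
and that
\[
\xi_m=\delta(a^{2m+1})\quad\text{and}\quad\zeta_m=\delta(a^{2m-1}b),
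\]
where $\delta$ is applied to the summand $\Pi_*(\F_2)$.

By Proposition \ref{prop:moore}, the class $\lambda_m$ generates $\Pi_{4m-1}(\R)$,
which has the same order as $\Pi_{4m-1}(\Z)$. The statement about $\Pi_*(\R)$ now
follows from \eqref{eq:fields}.

The same proposition shows that $\lambda_m$ reduces to $a^{2m-2}b$ over $\F_2$. Since
$\delta$ is $\Pi_*(\Z)$-linear,
\[
\lambda_m\xi_n=\delta(a^{2m+2n-1}b)=\zeta_{m+n},
\]
and $\lambda_m\zeta_n=0$ because $b^2=0$. A class in the image of $\delta$ vanishes
over $\Q$. Its reduction over $\F_2$ is then zero, since the reduction factors
through $\spe$. By linearity again, the product of two such classes is zero. Lastly,
$\lambda_m\lambda_n$ lies in a degree congruent to $2$ modulo $4$.
\end{proof}

Table \ref{tbl:Z} displays the first few groups.

\begin{table}[ht]
\caption{The groups $\Pi_n$ for $\Z$, $\R$, and $\F_2$\label{tbl:Z}}
\begin{tabular}{lllll}
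\hline
$n$&$\Pi_n(\Z)$&generator&$\Pi_n(\R)$&generator of $\Pi_n(\F_2)$\\ \hline
$0$&$\Z_{(2)}$&$1$&$\Z_{(2)}$&$1$\\
$1$&$\Z/2$&$\xi_0$&$0$&\\
$2$&$0$&&$0$&$a$\\
$3$&$\Z/8$&$\lambda_1$&$\Z/8$&$b$\\
$4$&$\Z/2$&$\zeta_1=\lambda_1\xi_0$&$0$&$a^2$\\
$5$&$\Z/2$&$\xi_1$&$0$&$ab$\\
$6$&$0$&&$0$&$a^3$\\
$7$&$\Z/16$&$\lambda_2$&$\Z/16$&$a^2b$\\
$8$&$\Z/2$&$\zeta_2=\lambda_2\xi_0=\lambda_1\xi_1$&$0$&$a^4$\\ \hline
\end{tabular}
\end{table}

\begin{eg}
Let $D$ be the ring of integers in a number field, with class group $\mathrm{Cl}$ and
with $g$ primes above $2$. Then $W^1(D)\cong\mathrm{Cl}/2$ \cite[IV.3]{MH}. For
$m\geq1$, the groups $\Pi_{4m-3}(D),\dots,\Pi_{4m}(D)$ are
\[
(\Z/2)^g,\qquad\mathrm{Cl}/2,\qquad W(D)/8m\oplus\mathrm{Cl}/2,\qquad
W(D)[8m]\oplus(\Z/2)^g .
\]
\end{eg}

\section{Connective Witt theory}

We use the following facts about $\KW$. It is a ring spectrum over $\Z$ that is
compatible with base change, and it is the usual Witt theory spectrum when $2$ is
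invertible \cite{CHN}. It is cellular \cite{KR}. The Bott class $\beta$ is a unit
that is defined over $\Z$. For a field $F$, the ring $\pi_*\KW(F)$ is
$W(F)[\beta^{\pm1}]$ if the characteristic is not $2$. In characteristic $2$ it is
$W(F)[\omega^{\pm1}]$, where $\omega$ is defined over $\F_2$ and $\omega^2=\beta$
\cite[Proposition 4.7]{Ro}.

Proposition \ref{prop:gersten} shows that $\pi_n\KW(\Z)$ is $\Z_{(2)}$, $\Z/2$, $0$,
$0$ when $n$ is $0$, $1$, $2$, $3$ modulo $4$. The map to $\pi_n\KW(\R)$ is an
isomorphism when $4$ divides $n$.

\begin{lemma}\label{lem:unit}
Let $F$ be a field of characteristic $2$. The unit $\Pi_n(F)\to\pi_n\KW(F)$ is an
isomorphism for even $n\geq0$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the generator of $\Pi_4(\K)$ that maps to $\beta$. By Lemma
\ref{lem:sp}, we have $\spe\gamma=a^2$. So the unit takes $a^2$ to
$\spe\beta=\beta$, and it must take $a$ to $\omega$. Now apply Proposition
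\ref{prop:char2}.
\end{proof}

Call an $\bS$-module \emph{sparse} if it is the colimit of a sequence
$0=X^{-1}\to X^0\to X^1\to\cdots$ in which $X^n/X^{n-1}$ is a finite sum of copies of
$\Sigma^{4n}\bS$.

\begin{lemma}\label{lem:lift}
\mbox{}
\begin{enumerate}
\item Every sparse module over $\R$ lifts, with its filtration, to $\Z$.
\item Let $X$ be sparse over $\Z$, and let $Y$ be either sparse over $\Z$ or $\KW$.
Then every map $X\to Y$ over $\R$ lifts to $\Z$.
\item A map of sparse modules over $\Z$ is an equivalence if it is one over $\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N(Y)$ be the fiber of $\Gamma(\Z,Y)\to\Gamma(\R,Y)$. For $Y$ as in (2), the
groups $\pi_nN(Y)$ are finite, and they vanish unless $n$ is $0$ or $1$ modulo $4$.
For $\bS$ this is Theorem \ref{thm:Z}, and it follows for sparse modules by induction
on the cells. For $\KW$ it follows from the computation above.

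The attaching maps of a sparse module lie in $\pi_{4n-1}X^{n-1}$. The obstruction to
lifting one of them lies in $\pi_{4n-2}N(X^{n-1})=0$. This proves (1) by induction.

For (2), consider the fiber of the map from the mapping spectrum over $\Z$ to the
mapping spectrum over $\R$. It is the limit of a tower whose layers are finite sums
of spectra $\Sigma^{-4n}N(Y)$. At each stage, $\pi_{-1}$ is zero and $\pi_0$ is
finite. The Milnor sequence shows that $\pi_{-1}$ of the limit is zero.

For (3), cellular $\bS$-modules over $\Z$ are equivalent to modules over the ring
spectrum $\Gamma(\Z,\bS)$, and similarly over $\R$. Base change is extension of
scalars. By Theorem \ref{thm:Z}, the map $\Gamma(\Z,\bS)\to\Gamma(\R,\bS)$ is a map
of connective rings that is an isomorphism on $\pi_0$. Extension of scalars therefore
preserves the lowest homotopy group of a module that is bounded below. Apply this to
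the cofiber of the given map.
\end{proof}

By Remark \ref{rmk:cells}, the spectrum $\kw$ over $\R$ is sparse. Let $X$ be a
sparse lift to $\Z$, with bottom cell $\bS\to X$. The sparse modules $X/\bS$ and
$\Sigma^4X$ are equivalent over $\R$. Lemma \ref{lem:lift} lifts this equivalence, so
there is a cofiber sequence
\begin{equation}\label{eq:res}
\bS\to X\xrightarrow{\varphi}\Sigma^4X\xrightarrow{d}\Sigma\bS
\end{equation}
over $\Z$ that lifts the real one. The same lemma gives a map $g\colon X\to\KW$ that
lifts the connective cover over $\R$. Its restriction to $\bS$ is the unit, because
$\pi_0\KW(\Z)=\pi_0\KW(\R)$.

\begin{lemma}\label{lem:cover}
Over every field $F$, the map $g\colon\pi_nX\to\pi_n\KW$ is an isomorphism for
$n\geq0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:lift}(2), there are classes $\beta_m$ in $\pi_{4m}X(\Z)$ that lift
the real classes $\beta^m$. We take $\beta_0$ to be the bottom cell. Then
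\[
g(\beta_m)=\beta^m\quad\text{and}\quad g\varphi(\beta_m)=(9^m-1)\beta^{m-1},
\]
and $d(\beta_{m-1})$ is an odd multiple of $\lambda_m$. Indeed, each of these
statements holds over $\R$, and it takes place in a group that is the same for $\Z$
and $\R$.

Now work over $F$. The groups $\pi_nX$ vanish for $n<0$. We use induction on $n$ and
the exact sequence
\[
\pi_{n-3}X\xrightarrow{d}\Pi_n\to\pi_nX\xrightarrow{\varphi}\pi_{n-4}X
\xrightarrow{d}\Pi_{n-1}.
\]

Suppose that $n$ is odd. Then $\pi_{n-4}X=0$. The first map is onto, because the
classes $\lambda_m$ generate the odd part of $\Pi_*(F)$ as a module over the even
part. So $\pi_nX=0$, as required.

Suppose that $n$ is even. Then $\pi_{n-3}X=0$, so $\Pi_n$ is the kernel of $\varphi$
on $\pi_nX$. In characteristic $2$, induction and Lemma \ref{lem:unit} show that
$\pi_{n-4}X=\Pi_{n-4}\cdot\beta_0$. The last map is multiplication by $b$, which is
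injective in even degrees. So $\pi_nX=\Pi_n$, and Lemma \ref{lem:unit} applies.

Finally, let $n$ be even and let the characteristic be different from $2$. The cases
$n=0$ and $n\equiv2\pmod4$ are immediate. Let $n=4m>0$. By induction, $\pi_{n-4}X$ is
free on $\beta_{m-1}$, and $\varphi(\beta_m)=(9^m-1)\beta_{m-1}$. The kernel of $d$ on
$\pi_{n-4}X$ is $8mW(F)\beta_{m-1}$, which is the image of $W(F)\beta_m$. So every
element of $\pi_nX$ has the form $x+w\beta_m$, with $x$ in $\Pi_n$ and $w$ in $W(F)$.

The map $g$ is onto because $g(\beta_m)=\beta^m$. By Theorem \ref{thm:BH20}, it takes
$\Pi_n$ isomorphically to $W(F)[8m]\beta^m$. If $g(x+w\beta_m)=0$, then $8mw=0$, and
hence $\varphi(x+w\beta_m)=0$. Thus $x+w\beta_m$ lies in $\Pi_n$, where $g$ is
injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
The spectrum $X$ is connective over every base. Let $G$ be the cofiber of $g$. By
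Lemma \ref{lem:cover}, it lies in $\SH(F)_{\leq-1}$ for every field $F$. So $g$ is
the connective cover over every field.

Let $D$ be a Dedekind domain, and let $h$ be the inclusion of its generic point.
There is a cofiber sequence
\[
\bigoplus_{\mathfrak p}i_{\mathfrak p*}i_{\mathfrak p}^!G\to G\to h_*h^*G .
\]
Since $G$ is a cellular $\bS$-module, Theorem \ref{thm:purity} gives
$i_{\mathfrak p}^!G\simeq\Sigma^{-1}i_{\mathfrak p}^*G$. Direct images and sums
preserve $\SH_{\leq-1}$, so $G$ lies in $\SH(D)_{\leq-1}$. Thus $g$ is the connective
cover over $D$. In particular $X\simeq\kw$ over $\Z$, and \eqref{eq:res} is the
desired sequence.
\end{proof}

\begin{thebibliography}{EHKSY}

\bibitem[AM]{AM} M.~Andrews and H.~Miller, \emph{Inverting the Hopf map},
J. Topol. \textbf{10} (2017). arXiv:1710.08018.

\bibitem[B18]{B18} T.~Bachmann, \emph{Motivic and real \'etale stable homotopy
theory}, Compos. Math. \textbf{154} (2018). arXiv:1608.08855.

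\bibitem[B22]{B22} T.~Bachmann, \emph{$\eta$-periodic motivic stable homotopy theory
over Dedekind domains}, J. Topol. \textbf{15} (2022). arXiv:2006.02086.

\bibitem[BEM]{BEM} T.~Bachmann, E.~Elmanto, and M.~Morrow,
\emph{$\mathbb A^1$-invariant motivic cohomology of schemes}, arXiv:2508.09915.

\bibitem[BH20]{BH20} T.~Bachmann and M.~J.~Hopkins, \emph{$\eta$-periodic motivic
stable homotopy theory over fields}, arXiv:2005.06778.

\bibitem[BH26]{BH26} T.~Bachmann and M.~J.~Hopkins, \emph{Motivic Eilenberg--Mac Lane
spaces at the characteristic}, arXiv:2611.02320.

\bibitem[BHo]{BHo} T.~Bachmann and M.~Hoyois, \emph{Norms in motivic homotopy theory},
Ast\'erisque \textbf{425} (2021).

\bibitem[BKWX]{BKWX} T.~Bachmann, H.~J.~Kong, G.~Wang, and Z.~Xu, \emph{The Chow
$t$-structure on the $\infty$-category of motivic spectra}, Ann. of Math.
\textbf{195} (2022).

\bibitem[Bo]{Bo} T.~Bouis, \emph{Weibel vanishing and the projective bundle formula
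for mixed characteristic motivic cohomology}, arXiv:2507.16501.

\bibitem[BK]{BK} T.~Bouis and A.~Kundu, \emph{Beilinson--Lichtenbaum phenomenon for
motivic cohomology}, arXiv:2506.09910.

\bibitem[CHN]{CHN} B.~Calm\`es, Y.~Harpaz, and D.~Nardin, \emph{A motivic spectrum
representing Hermitian $K$-theory}, preprint, 2024.

\bibitem[Ca]{Ca} R.~Carlier, \emph{Milnor-Witt $K$-theory in characteristic $2$},
preprint, 2023.

\bibitem[DFJK]{DFJK} F.~D\'eglise, J.~Fasel, F.~Jin, and A.~A.~Khan, \emph{On the
rational motivic homotopy category}, arXiv:2005.10147.

\bibitem[EHKSY]{EHKSY} E.~Elmanto, M.~Hoyois, A.~A.~Khan, V.~Sosnilo, and
M.~Yakerson, \emph{Modules over algebraic cobordism}, arXiv:1908.02162.

\bibitem[FS]{FS} M.~Frankland and M.~Spitzweck, \emph{Towards the dual motivic
Steenrod algebra in positive characteristic}, arXiv:1711.05230.

\bibitem[Ge]{Ge} T.~Geisser, \emph{Motivic cohomology over Dedekind rings},
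Math. Z. \textbf{248} (2004).

\bibitem[GL]{GL} T.~Geisser and M.~Levine, \emph{The $K$-theory of fields in
characteristic $p$}, Invent. Math. \textbf{139} (2000).

\bibitem[GI]{GI} B.~J.~Guillou and D.~C.~Isaksen, \emph{The $\eta$-inverted
$\R$-motivic sphere}, arXiv:1510.01283.

\bibitem[Ho]{Ho} M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology},
J. Reine Angew. Math. \textbf{702} (2015).

\bibitem[KR]{KR} K.~A.~Kumar and O.~R\"ondigs, \emph{A cellular absolute motivic ring
spectrum representing Hermitian $K$-theory}, preprint.

\bibitem[Le]{Le} M.~Levine, \emph{Convergence of Voevodsky's slice tower},
Doc. Math. \textbf{18} (2013).

\bibitem[MH]{MH} J.~Milnor and D.~Husemoller, \emph{Symmetric bilinear forms},
Springer, 1973.

\bibitem[Mo]{Mo} F.~Morel, \emph{$\mathbb A^1$-algebraic topology over a field},
Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[OR]{OR} K.~Ormsby and O.~R\"ondigs, \emph{The homotopy groups of the
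$\eta$-periodic motivic sphere spectrum}, arXiv:1906.11670.

\bibitem[R\"o]{Ro} O.~R\"ondigs, \emph{The zeroth stable homotopy groups of motivic
spheres over the integers}, arXiv:2610.03069.

\bibitem[SS]{SS} J.~Schmidt and F.~Strunk, \emph{Stable $\mathbb A^1$-connectivity
over Dedekind schemes}, arXiv:1602.08356.

\bibitem[S10]{S10} M.~Spitzweck, \emph{Relations between slices and quotients of the
algebraic cobordism spectrum}, Homology Homotopy Appl. \textbf{12} (2010), 335--351.

\bibitem[S18]{S18} M.~Spitzweck, \emph{A commutative $\mathbb P^1$-spectrum
representing motivic cohomology over Dedekind domains}, M\'em. Soc. Math. Fr.
\textbf{157} (2018). arXiv:1207.4078.

\bibitem[Wi]{Wi} G.~M.~Wilson, \emph{The eta-inverted sphere over the rationals},
arXiv:1708.06523.

\end{thebibliography}

\end{document}
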